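\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{wide, labelindent=0pt,label={\upshape(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Ho}{\mathcal H}
\newcommand{\gH}{\nabla_{\mathcal H}}
\newcommand{\hH}{\nabla^2_{\mathcal H}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title{Bochner's inequality and the Evans--Krylov theorem for H\"ormander vector fields}
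\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Evans--Krylov theorem for fully nonlinear equations built on smooth H\"ormander vector fields. The step and the ellipticity ratio are arbitrary, no group structure is assumed, and the drift may take part in the bracket condition. Viscosity solutions are shown to have a H\"older continuous horizontal gradient. If the equation is concave or convex and the right-hand side is H\"older continuous, they are classical solutions with H\"older continuous second horizontal derivatives. The exponents depend only on the number of vector fields and on the ellipticity constants. The proof combines a nonlinear version of Bochner's inequality for the full gradient with Liouville theorems on nilpotent groups. As applications, we obtain the smoothness of solutions of smooth concave equations and the classical regularity of solutions of hypoelliptic Bellman equations. The results cover Heisenberg groups, Carnot groups of any step and fully nonlinear kinetic equations.
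\end{abstract}

\section{Introduction}

The theorem of Evans \cite{Evans} and Krylov \cite{Krylov82} states that solutions of concave uniformly elliptic equations have H\"older continuous second derivatives. Together with the $C^{1,\alpha}$ estimate for equations without concavity, it is the basis of the regularity theory of fully nonlinear equations, see \cite{CC}. In stochastic control, sub-Riemannian geometry and kinetic theory, however, diffusion often acts only along a few vector fields, and the other directions are reached through brackets.

In this article we establish both estimates under H\"ormander's bracket condition.

\subsection{Geometric setting}

Let $X_0,X_1,\dots,X_n$, $n\ge1$, be smooth vector fields on an open set $\Omega\subset\R^m$ which, together with their iterated brackets, span $\R^m$ at every point. We write
\[
\gH u=(X_iu)_{1\le i\le n},\qquad \hH u=\Big(\tfrac12(X_iX_j+X_jX_i)u\Big)_{1\le i,j\le n},
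\]
and we study the equation
\begin{equation}\label{eq}
\cF[u]:=F(x,\gH u,\hH u)+X_0u=f.
\end{equation}
We normalize $F(x,0,0)=0$. We assume that, for constants $0<\lambda\le\Lambda$ and $K,\kappa\ge0$,
\begin{equation}\label{F1}
\lambda\tr N\le F(x,p,M+N)-F(x,p,M)\le\Lambda\tr N\qquad\text{if }N\ge0,
\end{equation}
and
\begin{equation}\label{F2}
\begin{aligned}
|F(x,p,M)-F(x,q,M)|&\le K|p-q|,\\
|F(x,p,M)-F(y,p,M)|&\le|x-y|\,(\kappa+K|p|+K|M|).
\end{aligned}
\end{equation}

\subsection{Regularity beyond the elliptic setting}

For linear equations the theory goes back to H\"ormander \cite{Hormander} and Rothschild--Stein \cite{RS}. Schauder estimates are available, also in the presence of a drift \cite{BZ}, and they apply to quasilinear equations \cite{Xu}. For fully nonlinear equations, comparison and strong maximum principles are proved in \cite{BM,BGo}, and Street \cite{Street} shows that solutions of smooth equations are smooth once they are known to be of class $C^{2,\alpha}$ in the intrinsic sense. The problem is to pass from continuous solutions to that class.

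In the elliptic case one applies the Harnack inequality of Krylov and Safonov \cite{KS} to difference quotients. Two difficulties arise for \eqref{eq}. The degenerate Harnack inequalities of \cite{GT,AGT,AT} cover measurable coefficients only under conditions of Cordes--Landis type, which restrict $\Lambda/\lambda$. Moreover, horizontal derivatives do not commute with the equation. Without restriction on $\Lambda/\lambda$, there are H\"older estimates for certain entire solutions on the Heisenberg group \cite{FV}, and derivative bounds for degenerate Bellman equations which are inherited from smooth data \cite{KrylovBook}. To our knowledge, interior $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates have remained open even for Pucci's equations, with general $\Lambda/\lambda$, on the first Heisenberg group.

Our main result is the following. The intrinsic spaces $C^{k,\alpha}_X$ are defined in Section~\ref{sec:setup}.

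\begin{theorem}\label{main}
There exist $\alpha_1,\alpha_2\in(0,1)$, depending only on $n,\lambda,\Lambda$, with the following property. Assume \eqref{F1} and \eqref{F2}. Let $u,f$ be bounded and continuous on $\Omega$, let $u$ be a viscosity solution of \eqref{eq}, and let $\Omega'\Subset\Omega$.
\begin{enumerate}
\item For $0<\alpha<\alpha_1$,
\[
\|u\|_{C^{1,\alpha}_X(\Omega')}\le C\big(\|u\|_\infty+\|f\|_\infty+\kappa\big).
\]
\item If $F$ is concave in $M$, or convex in $M$, and $f\in C^\alpha_X(\Omega)$ with $0<\alpha<\alpha_2$, then
\[
\|u\|_{C^{2,\alpha}_X(\Omega')}\le C\big(\|u\|_\infty+\|f\|_{C^\alpha_X(\Omega)}+\kappa\big),
\]
and \eqref{eq} holds at every point.
\end{enumerate}
The constant $C$ depends only on the vector fields and on $\Omega,\Omega',\lambda,\Lambda,K,\alpha$.
\end{theorem}

For $\alpha_1$ one can take any exponent for which the Euclidean $C^{1,\alpha}$ estimate holds in $\R^n$. The convexity assumption in (ii) cannot be dropped, already for elliptic equations \cite{NV}.

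\subsection{Bochner's inequality for the full gradient}

Our starting point is an idea of Baudoin and Yang \cite[Section 3.2]{BY}. They apply a horizontal Laplacian $\Delta_\Ho$ to the squared norm of the \emph{full} gradient. All the commutator terms of second order are then absorbed by completing squares, so that locally
\begin{equation}\label{BYineq}
\tfrac12\Delta_\Ho|\nabla u|^2\ge\langle\nabla u,\nabla\Delta_\Ho u\rangle-C|\nabla u|^2,
\end{equation}
in any step and without any symmetry. We use a version of \eqref{BYineq} for viscosity solutions of \eqref{eq}, in which the squares are completed by the matrix technique of Ishii and Lions \cite{IL}. It shows that every solution is locally a uniform limit of solutions with bounded full gradient.

These gradient bounds are not uniform. They do, however, make the H\"older seminorms finite, which is what Simon's blow-up method \cite{Simon} requires. The estimates are thereby reduced to Liouville theorems on a nilpotent group. There we remove the vertical variables one layer at a time, adapting the classical argument of Choquet--Deny \cite{CD} and Dynkin--Malyutov \cite{DM} for bounded harmonic functions.

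For the $C^{2,\alpha}$ estimate the second layer cannot be removed in this way. We show instead that the solution is concave in that layer. Its vertical derivatives are then almost constant on cylinders, and on cylinders the Euclidean weak Harnack inequality can be used. No subelliptic Harnack inequality enters the proof.

\subsection{Applications}

Theorem~\ref{main} has the following consequences.
\begin{enumerate}
\item \textbf{Smoothness:} viscosity solutions of smooth concave equations are $C^\infty$.
\item \textbf{Bellman equations:} continuous viscosity solutions of hypoelliptic Bellman equations, including kinetic ones, are classical.
\item \textbf{Entire solutions:} on a Carnot group, solutions of concave equations with at most quadratic growth are polynomials.
\end{enumerate}

\subsection{Structure of the paper}

Section 2 collects definitions and the known results that we use. Section 3 contains Bochner's inequality and the Lipschitz approximation. In Section 4 we prove a H\"older estimate and the Liouville theorems, and in Section 5 we deduce Theorem~\ref{main}. Sections 6 and 7 give the applications and the formulation on manifolds.

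\medskip
\textbf{Notations:}
\begin{itemize}
\item $\nabla$, $D^2$ and $|\cdot|$ are Euclidean. Matrices carry the Hilbert--Schmidt norm.
\item $\cM^+(M)=\Lambda\tr M_+-\lambda\tr M_-$ and $\cM^-(M)=-\cM^+(-M)$ are Pucci's operators.
\item $\cL_0^+\phi=\cM^+(\hH\phi)+X_0\phi$ and $\cL^+\phi=\cL_0^+\phi+K|\gH\phi|$. Thus $\cF[\psi+\phi]\le\cF[\psi]+\cL^+\phi$.
\end{itemize}

\section{Preliminaries}

\subsection{Setup and assumptions}\label{sec:setup}

We give weight $2$ to $X_0$ and weight $1$ to $X_1,\dots,X_n$. Weights add under brackets. Since our results are local, we assume that the brackets of weight at most $s$ span at every point, for some $s\ge3$. Let
\[
\mathfrak g=V_1\oplus\dots\oplus V_s
\]
be the free Lie algebra on $n+1$ generators with these weights, modulo the brackets of weight greater than $s$. Fix a basis of $\mathfrak g$ which consists of the generators and of iterated brackets. Let $Z_a$ be the corresponding brackets of the $X_i$, and $w_a$ their weights.

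Following \cite{NSW}, $d(x,y)$ is the infimum of the $r>0$ such that $x$ and $y$ are joined by an absolutely continuous curve $\gamma:[0,1]\to\Omega$ with
\[
\gamma'=\sum_ac_aZ_a(\gamma),\qquad |c_a|\le r^{w_a}.
\]
This is a distance, and locally $C^{-1}|x-y|\le d(x,y)\le C|x-y|^{1/s}$. If $X_0=0$, it is locally equivalent to the Carnot--Carath\'eodory distance. Its balls are denoted by $B(x,r)$.

The space $C_X^\alpha$ consists of the bounded functions which are $\alpha$-H\"older for $d$. We write $u\in C_X^{1,\alpha}$ if $u,X_1u,\dots,X_nu\in C_X^\alpha$. We write $u\in C_X^{2,\alpha}$ if, in addition, $X_0u$ and all $X_iX_ju$, $1\le i,j\le n$, belong to $C^\alpha_X$. Derivatives are taken along integral curves, and the norms are the obvious sums.

\begin{example}[Carnot groups]
If $X_1,\dots,X_n$ is a basis of the first layer of a Carnot group and $X_0=0$, then \eqref{eq} includes $F(\hH u)=f$. Adding a time variable and taking $X_0=-\partial_t$ gives the parabolic equation.
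\end{example}

\begin{example}[Kinetic equations]\label{kinetic}
On $\R^{1+2n}$, take $X_i=\partial_{v_i}$ and $X_0=-\partial_t-v\cdot\nabla_x$. Then \eqref{eq} includes $\partial_tu+v\cdot\nabla_xu=F(D_v^2u)-f$.
\end{example}

Viscosity solutions are understood as in \cite{CIL}. If $(\zeta,A)$ belongs to the closed superjet $\overline J^{2,+}u(x)$, choose a smooth $\phi$ with $(\nabla\phi,D^2\phi)(x)=(\zeta,A)$ and form the triple $(X_0\phi,\gH\phi,\hH\phi)(x)$. Let $\cJ^+u(x)$ be the set of these triples, and define $\cJ^-u(x)$ in the same way from subjets. An upper semicontinuous $u$ is a subsolution if $F(x,p,M)+p_0\ge f(x)$ for all $(p_0,p,M)\in\cJ^+u(x)$. Supersolutions are defined symmetrically. We freely use stability under locally uniform and half-relaxed limits \cite[Section 6]{CIL}.

\begin{remark}\label{normalize}
Let $u$ solve \eqref{eq} in an open subset of a Euclidean ball $U\Subset\Omega$. Let $\pi$ be smooth on $U$ and $A>0$. Then $(u-\pi)/A$ solves the equation with
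\[
\tilde F(x,p,M)=\frac{F(x,Ap+\gH\pi,AM+\hH\pi)-F(x,\gH\pi,\hH\pi)}{A},\qquad \tilde f=\frac{f-\cF[\pi]}A.
\]
The constants $\lambda,\Lambda,K$ and concavity in $M$ are preserved, and
\[
A\tilde\kappa+\operatorname{Lip}(\cF[\pi])\le C(\kappa+\|\pi\|_{C^3(U)}).
\]
If $\pi$ is constant, then $\tilde\kappa=\kappa/A$ and $\tilde f=f/A$.
\end{remark}

\subsection{Lifting and the model equation}\label{sec:lifting}

Let $G$ be the simply connected group of $\mathfrak g$, in exponential coordinates, with dilations $\delta_r$ and left invariant generators $\hat X_i$. We also use $d$, $\hH$ and $\cL_0^+$ on $G$, and we write $B_r=B(0,r)\subset G$.

The lifting and approximation theorem of Rothschild and Stein (\cite{RS}; see \cite[Chapter 10]{BB} for weighted fields) gives the following. Near any point of $\Omega$ one can add variables $y$ and find fields $\tilde X_i=X_i+\sum_lb_{il}(x,y)\partial_{y_l}$ whose brackets $\tilde Z_a$ form a frame. Moreover, with
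\[
\Phi_\xi(x)=\exp\Big(\sum_ax_a\tilde Z_a\Big)\xi,\qquad\Phi_{\xi,r}=\Phi_\xi\circ\delta_r,
\]
one has, uniformly for $\xi$ near the lifted point,
\begin{equation}\label{RSconv}
r^{w_a}\Phi_{\xi,r}^*\tilde Z_a\longrightarrow\hat Z_a\quad\text{in }C^\infty_{\rm loc}(G)\quad\text{as }r\to0.
\end{equation}

A viscosity solution $u(x)$ is also a viscosity solution of the lifted equation. Indeed, suppose that $u(x)-\phi(x,y)$ has a local maximum at $(x_0,y_0)$. After adding $\eps|y-y_0|^2$ to $\phi$, we have $D_y^2\phi(x_0,y_0)>0$. The local minimum $\psi(x)=\min_y\phi(x,y)$ is then smooth, $u-\psi$ has a local maximum at $x_0$, and $\phi$ touches $\psi$ from above at $(x_0,y_0)$. Hence $\tilde\cF[\phi]\ge\cF[\psi]\ge f$ there, and we let $\eps\to0$. Supersolutions are treated alike.

Short curves project and lift with the same controls $c_a$. Therefore H\"older bounds on $f$ lift, and H\"older bounds on $u$ and its derivatives descend. \emph{It suffices to prove Theorem~\ref{main} for the lifted fields, and until the end of Section 5 we drop the tildes.}

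We fix small concentric Euclidean balls $U'\Subset U$ around the lifted point, such that the maps $\Phi_\xi^{-1}$, $\xi\in U$, are defined on $U$ with uniformly bounded derivatives of each order. All equations are posed on subsets of $U$. From \eqref{RSconv} we get
\begin{equation}\label{distconv}
r^{-1}d(\Phi_{\xi,r}x,\Phi_{\xi,r}y)\longrightarrow d(x,y)\quad\text{as }r\to0,
\end{equation}
uniformly for $\xi\in U$ and $x,y$ in compact sets. Indeed, by Gronwall's lemma the same bounded controls give nearby curves for the two frames in \eqref{RSconv}, and an error $\eps$ at the endpoint costs at most $C\eps^{1/s}$. In particular, for $r\le r_0\le 1$ with $r_0$ small,
\begin{equation}\label{balls}
B(\xi,r/2)\subset U_r(\xi):=\Phi_\xi(B_r)\subset B(\xi,2r).
\end{equation}

A \emph{model solution} is a continuous viscosity solution, on an open subset of $G$, of
\begin{equation}\label{model}
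F(\hH u)+\hat X_0u=0
\end{equation}
for some $F=F(M)$ satisfying \eqref{F1}. Here we do not require $F(0)=0$. We say that it is \emph{of concave type} if $F$ is concave.

Let $z\in V_1=\R^n$ and $t\in V_2$ denote the first two components of a point of $G$. Let $\cP_0$ be the constants, $\cP_1$ the affine functions of $z$, and $\cP_2$ the sums of a polynomial of degree at most two in $z$ and a linear function of $t$. These spaces are invariant under left translations and dilations. Model solutions, and those of concave type, are preserved by left translations, dilations, multiplication by positive constants and addition of elements of $\cP_2$.

\begin{lemma}\label{constant}
If $u$ solves \eqref{eq} in $U_r(\xi)$ and $r\le r_0$, then
\[
\sup_{U_r(\xi)}|f|\le Cr^{-2}\sup_{U_r(\xi)}|u|+\osc_{U_r(\xi)}f.
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(B_1)$ with $\chi(0)=1$, and set $\chi_r=\chi\circ\Phi_{\xi,r}^{-1}$. For $A>2\sup|u|$, the function $u+A\chi_r$ has an interior maximum. There $f\le\cL^+(-A\chi_r)\le CAr^{-2}$, by \eqref{RSconv}. Similarly, $f\ge-CAr^{-2}$ at a minimum of $u-A\chi_r$.
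\end{proof}

\begin{lemma}\label{blowup}
Let $u_j$ solve \eqref{eq} with data $F_j,f_j,\kappa_j$ and fixed $\lambda,\Lambda,K$. Let $\xi_j\in U$, $r_j\to0$ and $r_j^3\kappa_j\to0$. Suppose that, locally uniformly on an open subset of $G$, $u_j\circ\Phi_{\xi_j,r_j}\to v$ and $r_j^2f_j\circ\Phi_{\xi_j,r_j}$ tends to a constant. Then $v$ is a model solution. It is of concave type if the $F_j$ are concave in $M$.
\end{lemma}

\begin{proof}
The functions $\hat F_j(M)=r_j^2F_j(\xi_j,0,r_j^{-2}M)$ satisfy \eqref{F1} and vanish at $0$, so a subsequence converges locally uniformly. For $x$ in a compact set, \eqref{F2} gives
\[
\big|r_j^2F_j(\Phi_{\xi_j,r_j}x,r_j^{-1}p,r_j^{-2}M)-\hat F_j(M)\big|\le Kr_j|p|+Cr_j(r_j^2\kappa_j+K|M|).
\]
We conclude by \eqref{RSconv} and stability.
\end{proof}

\subsection{Euclidean estimates and propagation of maxima}

We use three results in $\R^n$, from \cite[Theorem 4.8, Corollary 5.7, Theorem 6.6]{CC}. Their constants depend only on $n,\lambda,\Lambda$. First, if $w\ge0$ is continuous and $\cM^-(D^2w)\le A$ in $\{|z-z_0|<2\rho\}$, with $A\ge0$, then
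\begin{equation}\label{weakH}
\Big(\rho^{-n}\big|\{w\ge1\}\cap\{|z-z_0|<\rho\}\big|\Big)^{1/\eps_0}\le C\Big(\inf_{|z-z_0|<\rho}w+A\rho^2\Big).
\end{equation}
Next, there are $\bar\alpha_1,\bar\alpha_2\in(0,1)$ such that viscosity solutions of $F(D^2u)=0$ in $\{|z|<R\}$ satisfy
\begin{equation}\label{euclid}
[D^ku]_{C^{\bar\alpha_k}(\{|z|<R/2\})}\le CR^{-k-\bar\alpha_k}\sup_{|z|<R}|u|
\end{equation}
for $k=1$, and for $k=2$ if $F$ is concave. The usual term $|F(0)|$ is controlled by $R^{-2}\sup|u|$, as in Lemma~\ref{constant}.

The next lemma is Bony's maximum principle \cite{Bony}. We include the proof for $\cL_0^+$; see also \cite{BGo}.

\begin{lemma}\label{SMP}
Let $X_0,\dots,X_n$ be left invariant fields on a Lie group, and let $w$ be an upper semicontinuous viscosity solution of $\cL_0^+w\ge0$ in an open set $O$. The set $S$ where $w$ attains its maximum is invariant under the forward flows of $\pm X_1,\dots,\pm X_n$ and $X_0$, as long as they remain in $O$.
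\end{lemma}

\begin{proof}
We may assume that $\max w=0$. Let $\phi$ be smooth, and suppose that $\phi|_S$ has a local minimum at $x$, with $\phi(x)=0$. The functions $jw-\phi-|\cdot-x|^4$ have local maxima converging to $x$ as $j\to\infty$. Hence $\cL_0^+\phi(x)\ge0$. Applying this to $\phi-\mu\phi^2$ and letting $\mu\to\infty$, we get $\gH\phi(x)=0$.

By the Bony--Brezis theorem \cite{Bony,Brezis}, $S$ is forward invariant under a smooth field $Y$ if $Y\phi(x)\ge0$ for all such $\phi$ and $x$. Thus $S$ is invariant under $\pm X_i$ for $i\ge1$. By Chow's theorem, it is locally a union of plaques of the foliation defined by the Lie algebra generated by $X_1,\dots,X_n$.

Let $\Pi$ be the local projection along plaques onto a transversal through $x$. Then $\phi\circ\Pi|_S$ has a local minimum at $x$, and $\hH(\phi\circ\Pi)=0$. Since $d\phi(x)$ vanishes along the plaque, it equals $d(\phi\circ\Pi)(x)$. Therefore $X_0\phi(x)=\cL_0^+(\phi\circ\Pi)(x)\ge0$, which gives the invariance under $X_0$.
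\end{proof}

\begin{remark}\label{bigballs}
In $G$, the set of points reached from $0$ by concatenating these flows has nonempty interior, by Krener's theorem \cite{Krener}. It is invariant under dilations, so it contains balls of arbitrarily large radius.
\end{remark}

\section{Bochner's inequality and Lipschitz approximation}

\subsection{Bochner's inequality for viscosity solutions}

\begin{proposition}\label{Bochner}
There is a constant $C_0$, depending only on the vector fields and on $\lambda,\Lambda,K$, with the following property. Let $u$ be a subsolution of $\cF[u]=f$ and $v$ a supersolution of $\cF[v]=g$, with $f,g$ continuous. Let $\phi$ be smooth and $L>0$. If
\[
u(x)-v(y)-\tfrac L2|x-y|^2-\phi(x)
\]
has a local maximum at $(x,y)\in U\times U$, then
\begin{equation}\label{twopoint}
\cL^+\phi(x)\ge f(x)-g(y)-C_0L|x-y|^2-\kappa|x-y|.
\end{equation}
\end{proposition}

To recognize \eqref{BYineq}, take $u=v$ smooth. As $L\to\infty$, the function $L\sup_y(u(x)-u(y)-\frac L2|x-y|^2)$ tends to $\frac12|\nabla u|^2$, and $L(x-y)$ tends to $\nabla u$. After multiplication by $L$, \eqref{twopoint} corresponds to
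\[
\tfrac12\cL^+|\nabla u|^2\ge\langle\nabla u,\nabla\cF[u]\rangle-C_0|\nabla u|^2-\kappa|\nabla u|.
\]
The proof rests on the following lemma, which produces the square of the horizontal Hessian.

\begin{lemma}\label{square}
Let $u$ and $-v$ be upper semicontinuous. Suppose that $u(x)-v(y)-\frac L2|x-y|^2$ has a local maximum at $(x,y)\in U\times U$, and set $h=|x-y|$. Then there exist $(p_0,p,M)\in\cJ^+u(x)$ and $(q_0,q,N)\in\cJ^-v(y)$ such that
\[
|q|\le CLh,\qquad|p_0-q_0|+|p-q|\le CLh^2,\qquad M\le N-\frac cLN^2+CLh^2I,
\]
where $c,C>0$ depend only on the vector fields.
\end{lemma}

\begin{proof}
Put $\zeta=L(x-y)$. By \cite[Theorem 3.2]{CIL}, there are $(\zeta,A)\in\overline J^{2,+}u(x)$ and $(\zeta,B)\in\overline J^{2,-}v(y)$ such that $-3LI\le A,B\le3LI$ and
\[
\langle Ae,e\rangle-\langle Be',e'\rangle\le3L|e-e'|^2\qquad\text{for all }e,e'.
\]
We take the associated triples. The first order bounds follow from $p_i=\langle\zeta,X_i(x)\rangle$ and $q_i=\langle\zeta,X_i(y)\rangle$.

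Let $\sigma$ be the matrix with columns $X_1,\dots,X_n$. Set $M_0=\sigma(x)^TA\sigma(x)$ and $N_0=\sigma(y)^TB\sigma(y)$. Then $M=M_0+\Gamma(x)\zeta$ and $N=N_0+\Gamma(y)\zeta$, where $\Gamma$ is a smooth field of linear maps. Choose $e=\sigma(x)a$ and $e'=\sigma(y)(a+b)$. Since $|N_0|\le CL$, we obtain
\[
\langle(M_0-N_0)a,a\rangle\le CLh^2|a|^2+2\langle N_0a,b\rangle+CL|b|^2.
\]
Minimizing over $b$ gives $M_0-N_0\le CLh^2I-N_0^2/(CL)$. It remains to note that $|(\Gamma(x)-\Gamma(y))\zeta|\le CLh^2$ and $N^2\le2N_0^2+CL^2h^2I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Bochner}]
Apply Lemma~\ref{square} to $u-\phi$ and $v$. The viscosity inequalities, \eqref{F1} and \eqref{F2} give
\begin{align*}
f(x)-g(y)-\cL^+\phi(x)&\le F(x,p,M)-F(y,q,N)+p_0-q_0\\
&\le-\frac{c\lambda}L|N|^2+Kh|N|+CLh^2+\kappa h.
\end{align*}
The sum of the first two terms is at most $K^2Lh^2/(4c\lambda)$.
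\end{proof}

Recall from \cite[Lemma 3.1]{CIL} that, if the function in Proposition~\ref{Bochner} is maximized over the square of a compact set and $L\to\infty$, then $L|x-y|^2\to0$ and $x$ accumulates only at maximum points of $u-v-\phi$. The arguments above apply equally on bounded subsets of $G$.

\begin{corollary}\label{differences}
Let $u,u_1,u_2$ solve the same equation \eqref{model}. Then $\cL_0^+(u_1-u)\ge0$ in the viscosity sense. If $F$ is concave, then also $\cL_0^+(u_1+u_2-2u)\ge0$.
\end{corollary}

\begin{proof}
Letting $L\to\infty$ in \eqref{twopoint} near a strict local maximum, we see that a subsolution minus a supersolution satisfies $\cL_0^+\ge0$. It remains to show that $(u_1+u_2)/2$ is a subsolution when $F$ is concave. Near a strict local maximum of $u_1+u_2-2\phi$, apply Lemma~\ref{square} to $u_1-2\phi$ and $-u_2$. This gives
\[
F(M+2\hH\phi(x))+p_0+2\hat X_0\phi(x)\ge0,\qquad F(-N)-q_0\ge0.
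\]
By concavity and \eqref{F1}, $F(\hH\phi(x))+\hat X_0\phi(x)\ge-CLh^2$. We let $L\to\infty$.
\end{proof}

\subsection{Approximation by solutions with bounded full gradient}

\begin{theorem}\label{approx}
Let $u$ be a continuous solution of \eqref{eq} near a point of $U$, with $f$ continuous. Then there are a neighborhood $D$ of this point, and Euclidean Lipschitz solutions $u_j$ of $\cF[u_j]=f_j$ in $D$, such that $u_j\to u$ and $f_j\to f$ uniformly on $D$.
\end{theorem}

\begin{proof}
\emph{The domain.} As in \cite{Bony}, we use a thin lens. Take the point as the origin. Since $X_1(0)\ne0$ after lifting, there is a linear function $\ell$ with $X_1\ell(0)=1$. Set
\[
g_\pm=\rho^2-|x|^2\pm\ell(x),\qquad D=\{g_+>0,\ g_->0\},\qquad W_\pm=g_\pm-\mu g_\pm^2.
\]
On $\overline D$ we have $|x|\le\rho$ and $0\le g_\pm\le\eta:=2\rho^2$. For small $\rho$, we also have $|\gH g_\pm|^2\ge1/2$ and $\cL^+g_\pm\le C$, with $C>0$ independent of $\rho$. If $2\mu\eta\le1$, it follows that $\cL^+W_\pm\le C-\mu\lambda$. We fix $\mu$ large and then $\rho$ small, so that, with $C_1=C_0+1$,
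\[
\cL^+W_\pm\le-1,\qquad0\le W_\pm\le\eta\quad\text{on }\overline D,\qquad32C_1\eta\le1.
\]
The Lipschitz function $b=\min(W_+,W_-)$ vanishes on $\partial D$.

\emph{Comparison and existence.} Let $v_1$ be a subsolution and $v_2$ a supersolution in $D$, semicontinuous on $\overline D$, with right-hand sides $h_1,h_2\in C(\overline D)$. Let $\tau>\|h_1-h_2\|_\infty$. Using \eqref{twopoint} with $\phi=\tau W_+$ and $L\to\infty$, we see that $v_1-v_2-\tau W_+$ attains its maximum on $\partial D$. Thus
\begin{equation}\label{comparison}
\max_{\overline D}(v_1-v_2)\le\max_{\partial D}(v_1-v_2)+\eta\|h_1-h_2\|_\infty.
\end{equation}
Choose smooth functions $\phi_j\to u$ and $f_j\to f$ uniformly on $\overline D$. For $A_j$ large, $\phi_j+A_jb$ is a supersolution and $\phi_j-A_jb$ is a subsolution of $\cF=f_j$. Perron's method \cite[Theorem 4.1]{CIL} gives a solution $u_j\in C(\overline D)$ between them. By \eqref{comparison}, $u_j\to u$ uniformly.

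\emph{The gradient bound.} Fix $j$ and write $v=u_j$. Thanks to the barriers, there is $A>\kappa+\operatorname{Lip}(f_j)$ such that $|v(x)-v(y)|\le A|x-y|$ whenever $x$ or $y$ lies on $\partial D$. Define
\[
m(L)=\max_{\overline D\times\overline D}\Big(v(x)-v(y)-\frac L2|x-y|^2\Big)\ge0,\qquad\tau=8C_1m(L/2)+\frac{2A^2}L.
\]
Let $(x,y)$ maximize $\Psi=v(x)-v(y)-\frac L2|x-y|^2-\tau W_+(x)$, and put $h=|x-y|$. Then
\[
m(L)-\tau\eta\le\max\Psi\le m(L/2)-\tfrac L4h^2,
\]
so that $Lh^2\le4m(L/2)+4\tau\eta$. If both points were in $D$, Proposition~\ref{Bochner} would give
\[
\tau\le C_0Lh^2+Ah\le C_1Lh^2+\frac{A^2}L\le\frac\tau2+\frac\tau8,
\]
which is impossible. Hence one of them lies on $\partial D$, and $\max\Psi\le A^2/(2L)$. Therefore
\[
m(L)\le\frac{A^2}{2L}+\tau\eta\le\frac14m(L/2)+\frac{A^2}L.
\]
By iteration, $Lm(L)$ is bounded for $L\ge1$. Taking $L=1/|x-y|$ for arbitrary nearby points $x,y$ shows that $v$ is Lipschitz.
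\end{proof}

\section{H\"older estimate and Liouville theorems}

\subsection{Removing the vertical variables}

Let $k\in\{0,1,2\}$ and $k<\beta<k+1$. For a function on $G$, we set
\[
E_k(u;x,r)=\min_{P\in\cP_k}\ \sup_{B(x,r)}|u-P|,
\]
and we consider the condition
\begin{equation}\label{growth}
E_k(u;x,r)\le Cr^\beta\qquad\text{for all }x\in G,\ r\ge1.
\end{equation}
For $P\in\cP_k$ and $R\ge r$, we have $\sup_{B_R}|P|\le C(R/r)^k\sup_{B_r}|P|$. Let $P_x$ realize $E_k(u;x,1)$. Comparing the best approximations at successive dyadic radii, we deduce from \eqref{growth} that
\begin{equation}\label{growth2}
\sup_{B(x,R)}|u-P_x|\le C'R^\beta\qquad\text{for all }x\in G,\ R\ge1.
\end{equation}
We call $u$ \emph{tame of order $\beta$} if \eqref{growth} holds and if every sequence $x_j\in G$ has a subsequence along which $u(x_j\,\cdot)-P_j$ converges locally uniformly, for suitable $P_j\in\cP_k$. We denote by $G_l$ the normal subgroup $\exp(V_l\oplus\dots\oplus V_s)$, with $G_{s+1}=\{0\}$.

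\begin{lemma}\label{sliding}
Let $u$ be a model solution on $G$ which is tame of order $\beta$.
\begin{enumerate}
\item We have $u(xg)=u(x)$ for all $x\in G$ and $g\in G_{k+1}$.
\item If $k=2$ and $u$ is of concave type, then $u=u(z,t)$ is concave in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We argue by downward induction. Suppose that $l\ge k+1$ and that $u$ is invariant under $G_{l+1}$. Let $g\in\exp V_l$. Since $g$ is central modulo $G_{l+1}$, we have $u(xg)=u(gx)$, and this function solves the same equation as $u$. By Corollary~\ref{differences}, $v(x)=u(xg)-u(x)$ satisfies $\cL_0^+v\ge0$.

The elements of $\cP_k$ are invariant under right translation by $g$, and $d(x,xg^J)=J^{1/l}d(0,g)$. Hence \eqref{growth} gives, for all $x$ and all integers $J\ge1$,
\begin{equation}\label{telescope}
\Big|\sum_{i=0}^{J-1}v(xg^i)\Big|=|u(xg^J)-u(x)|\le C_gJ^{\beta/l}.
\end{equation}
In particular $\mu=\sup v$ is finite. Choose $x_j$ with $v(x_j)\to\mu$. By tameness, a subsequence of $v(x_j\,\cdot)$ converges locally uniformly. The limit $v_\infty$ satisfies $\cL_0^+v_\infty\ge0$, obeys the bound on the sums in \eqref{telescope}, and attains its maximum $\mu$ at $0$.

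By Lemma~\ref{SMP} and Remark~\ref{bigballs}, $v_\infty=\mu$ on balls of arbitrarily large radius. Thus $J|\mu|\le C_gJ^{\beta/l}$ for every $J$. Since $\beta<l$, we get $\mu=0$, that is, $u(xg)\le u(x)$ for all $x$. Replacing $g$ by $g^{-1}$ gives equality, which completes the induction.

(ii) Let $g\in\exp V_2$ and $w(x)=u(xg)+u(xg^{-1})-2u(x)$. By (i) and Corollary~\ref{differences}, $\cL_0^+w\ge0$. For $P\in\cP_2$, the map $i\mapsto P(xg^i)$ is affine. Therefore
\[
\Big|\sum_{|i|<J}(J-|i|)\,w(xg^i)\Big|=|u(xg^J)+u(xg^{-J})-2u(x)|\le C_gJ^{\beta/2}.
\]
The argument of (i) now gives $J^2|\sup w|\le C_gJ^{\beta/2}$. Hence $w\le0$, and $u$ is concave in $t$.
\end{proof}

\subsection{The H\"older estimate}

\begin{theorem}\label{holder}
Let $u$ be a continuous solution of \eqref{eq} in $B(\xi,r)\Subset U$, with $r\le r_0$ and $f$ continuous. Set $\mathcal N=\|u\|_\infty+r^2\|f\|_\infty+r^3\kappa$. Then
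\[
|u(x)-u(y)|\le C\mathcal N\Big(\frac{d(x,y)}r\Big)^{1/2},\qquad x,y\in B(\xi,r/2),
\]
where $C$ depends only on the vector fields and on $\lambda,\Lambda,K$.
\end{theorem}

\begin{proof}
Assume first that $u$ is $\frac12$-H\"older for $d$ on $B(\xi,r)$. With $\varrho(x)=r-d(\xi,x)$, the quantity
\[
S=\sup\Big\{\varrho(x)^{1/2}\frac{|u(x)-u(y)|}{d(x,y)^{1/2}}:\ 0<d(x,y)\le\frac{\varrho(x)}2\Big\}
\]
is then finite. It suffices to show that $S\le C\mathcal N$.

If this fails, Remark~\ref{normalize} gives a sequence of balls, equations and solutions with $S_j=1$ and $\mathcal N_j\to0$. Choose $x_j,y_j$ at which the quotient is at least $1/2$. Put $\ell_j=d(x_j,y_j)$ and $\eps_j=\ell_j/\varrho_j(x_j)$. Then $\eps_j^{1/2}\le4\|u_j\|_\infty\to0$, and so $\ell_j\to0$. Define
\[
v_j=\eps_j^{-1/2}\big(u_j\circ\Phi_{x_j,\ell_j}-u_j(x_j)\big).
\]
On $B(x_j,R\ell_j)$ we have $\varrho_j\ge(1-R\eps_j)\varrho_j(x_j)$. Hence, by \eqref{distconv},
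\[
|v_j(x)-v_j(y)|\le d(x,y)^{1/2}+o(1)
\]
uniformly on compact subsets of $G$. A subsequence converges locally uniformly to a function $v$ with $v(0)=0$ and $|v(x)-v(y)|\le d(x,y)^{1/2}$. The points $\Phi_{x_j,\ell_j}^{-1}(y_j)$ are bounded by \eqref{balls}, and $|v_j|\ge1/2$ there. So $v$ is not constant.

On the other hand,
\[
\eps_j^{-1/2}\big(\ell_j^2\|f_j\|_\infty+\ell_j^3\kappa_j\big)\le\eps_j^{3/2}\mathcal N_j\to0.
\]
By Lemma~\ref{blowup}, $v$ is a model solution on $G$. By the Arzel\`a--Ascoli theorem it is tame of order $1/2$. Lemma~\ref{sliding} with $k=0$ shows that $v$ is constant, a contradiction.

Now let $u$ be only continuous. The estimate just proved applies on small balls to the Lipschitz solutions of Theorem~\ref{approx}, uniformly in $j$. Therefore $u$ is locally $\frac12$-H\"older. We can then apply the first part to $u$ in $B(\xi,r')$, and let $r'\uparrow r$.
\end{proof}

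\begin{corollary}\label{compact}
A locally uniformly bounded sequence of model solutions has a subsequence which converges locally uniformly to a model solution. Concave type is preserved. In particular, a model solution on $G$ which satisfies \eqref{growth} is tame.
\end{corollary}

\begin{proof}
We move $F_j(0)$ to the right-hand side of \eqref{model} and apply the previous results to the fields $\hat X_i$. Lemma~\ref{constant} bounds $F_j(0)$, so a subsequence of $F_j$ converges. Theorem~\ref{holder} gives equicontinuity, and stability applies. The last assertion follows from \eqref{growth2}.
\end{proof}

\subsection{Liouville theorems of first and second order}

\begin{theorem}\label{liouville}
Let $\alpha_1=\bar\alpha_1$. There is $\alpha_2\in(0,\bar\alpha_2]$, depending only on $n,\lambda,\Lambda$, such that the following holds. Let $k\in\{1,2\}$ and $k<\beta<k+\alpha_k$. Let $u$ be a model solution on $G$, of concave type if $k=2$. If $u$ satisfies \eqref{growth}, then $u\in\cP_k$.
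\end{theorem}

The case $k=2$ requires two lemmas on the quotient $G'=G/G_3$. This group depends only on $n$. Its points are $(z,t)$, with $t=(t',t_0)\in V_2=\bigwedge^2\R^n\oplus\R e_0$, and its generators are
\[
X_i=\partial_{z_i}+\tfrac12(z\wedge e_i)\cdot\nabla_{t'},\qquad X_0=\partial_{t_0}.
\]
Viscosity inequalities for $G_3$-invariant functions pass to $G'$, because test functions can be pulled back. We write $Q_R=\{|z|<R,\ |t|<R^2\}$.

The first lemma is a growth estimate for cylindrical sets.

\begin{lemma}\label{cylinder}
Let $a>0$, $0<\sigma<1/2$ and $|\bar t-6e_0|<1$. There is $c>0$, depending only on these data and on $n,\lambda,\Lambda$, with the following property. Let $w\ge0$ be continuous, with $\cL_0^+(-w)\ge0$ in $Q_3$. Suppose that $w\ge1$ on $A\times\{|t-\bar t|\le\sigma\}$, where $A\subset\{|z|<1\}$ has measure at least $a$. Then $w\ge c$ on $Q_2$.
\end{lemma}

\begin{proof}
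Otherwise there are $w_j$ and $A_j$ with $\inf_{Q_2}w_j\to0$. The lower half-relaxed limit $\underline w$ of $\min(w_j,1)$ is nonnegative, satisfies $\cL_0^+(-\underline w)\ge0$, and vanishes at a point of $\overline{Q_2}$. The slices $Q_3\cap\{t_0=\text{const}\}$ are connected, and $X_1,\dots,X_n$ are bracket generating on them. By Lemma~\ref{SMP},
\begin{equation}\label{zero}
\underline w=0\quad\text{on }Q_3\cap\{t_0\ge4\}.
\end{equation}

Let $\psi(t)=2|t-\bar t|^2/\sigma^2$ and, for $|z|<3$,
\[
\hat w_j(z)=\min\Big\{1,\ \min_{|t-\bar t|\le\sigma}\big(w_j(z,t)+\psi(t)\big)\Big\}.
\]
This function is continuous and nonnegative, and it equals $1$ on $A_j$. We claim that $\cM^-(D^2\hat w_j)\le C_\sigma$, with $C_\sigma\ge0$ independent of $j$. Let $\phi(z)$ touch $\hat w_j$ from below at $z$. If $\hat w_j(z)=1$, then $D^2\phi(z)\le0$. Otherwise the inner minimum is attained at an interior point $t$, and $\phi-\psi$ touches $w_j$ from below at $(z,t)$. This gives
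\[
\cM^-(D^2\phi(z))\le\cL_0^+\psi(z,t)\le C_\sigma,
\]
as claimed.

Fix $\rho<1/2$. By covering the unit ball and passing to a subsequence, we find $|z_0|<1$ such that $|A_j\cap\{|z-z_0|<\rho\}|\ge c_na\rho^n$ for all $j$. By \eqref{zero}, $\underline w(z_0,\bar t)=0$, so $\inf_{|z-z_0|<\rho}\hat w_j\to0$. Now \eqref{weakH} yields $(c_na)^{1/\eps_0}\le CC_\sigma\rho^2$. This is false for small $\rho$.
\end{proof}

Suppose that $u(z,t)$ is continuous and concave in $t$. We denote by $\mathcal K_R\subset V_2$ the set of all supergradients of $u(z,\cdot)$ at $t$, for $(z,t)\in Q_R$, and we set $\omega(R)=\operatorname{diam}\mathcal K_R$. The second lemma shows that this diameter decays.

\begin{lemma}\label{decayomega}
There is $\vartheta\in(0,1)$, depending only on $n,\lambda,\Lambda$, such that $\omega(R)\le\vartheta\,\omega(4R)$ for every $R>0$ and every entire model solution $u(z,t)$ which is concave in $t$.
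\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of concave $1$-Lipschitz functions on $\{|t|\le9\}$ which vanish at $0$. It is compact for the uniform norm. Each $\gamma\in\mathcal C$ is differentiable at some point $t_\gamma$ with $|t_\gamma-6e_0|<1$. Limits of supergradients of a uniformly convergent sequence of concave functions are supergradients of the limit. Hence there are $\sigma_\gamma\in(0,1/2)$ and an open neighborhood of $\gamma$ in $\mathcal C$ whose elements have all their supergradients on $\{|t-t_\gamma|\le2\sigma_\gamma\}$ within $1/6$ of $\nabla\gamma(t_\gamma)$. We fix a finite cover of $\mathcal C$ by such neighborhoods. It depends only on $n$.

By scaling, we may assume that $R=1$ and $\omega(4)=1$. Fix a unit vector $e\in V_2$. Subtracting $\langle b,t\rangle$ from $u$, where $b$ minimizes $\langle e,\cdot\rangle$ on $\overline{\mathcal K_4}$, we may assume that $\mathcal K_4$ lies in the closed unit ball and that $\langle e,\mathcal K_4\rangle\subset[0,1]$. For $0<h<1$, let
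\[
v_h(z,t)=\frac{u(z,t+he)-u(z,t)}h.
\]
Then $0\le v_h\le1$ in $Q_3$, and $\cL_0^+(\pm v_h)\ge0$ by Corollary~\ref{differences}.

For $|z|<1$, the function $u(z,\cdot)-u(z,0)$ belongs to $\mathcal C$. One of the chosen neighborhoods, say that of $\gamma$, contains it for all $z$ in an open set $A$ of measure at least $a(n)>0$. Let $h<\sigma_\gamma$. On $A\times\{|t-t_\gamma|\le\sigma_\gamma\}$ we have $v_h\ge1/3$ if $\langle e,\nabla\gamma(t_\gamma)\rangle\ge1/2$, and $1-v_h\ge1/3$ otherwise.

We apply Lemma~\ref{cylinder} to $3v_h$ or to $3(1-v_h)$. It gives $c=c(n,\lambda,\Lambda)\in(0,1)$ such that $v_h\ge c$ on $Q_2$ or $v_h\le1-c$ on $Q_2$. A supergradient $b$ at $(z,t)\in Q_1$ satisfies
\[
v_h(z,t)\le\langle e,b\rangle\le v_h(z,t-he).
\]
Thus $\langle e,\mathcal K_1\rangle$ is contained in an interval of length $1-c$. Since $e$ is arbitrary, $\omega(1)\le1-c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
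By Corollary~\ref{compact}, $u$ is tame. If $k=1$, Lemma~\ref{sliding} shows that $u$ depends only on $z$. It then solves $F(D^2u)=0$ in $\R^n$. By \eqref{growth2} and \eqref{euclid} with $R\to\infty$, it is affine.

Let $k=2$, and set $\alpha_2=\min\{\bar\alpha_2,\log_4(1/\vartheta)\}$. By Lemma~\ref{sliding}, $u=u(z,t)$ is concave in $t$. Concavity and \eqref{growth2} give $\omega(R)\le CR^{\beta-2}$ for $R\ge1$. By Lemma~\ref{decayomega},
\[
\omega(R)\le\vartheta^j\omega(4^jR)\le C(\vartheta4^{\beta-2})^jR^{\beta-2}\longrightarrow0\quad\text{as }j\to\infty.
\]
Hence $u=\langle b,t\rangle+u_0(z)$ for a fixed vector $b$. The function $u_0$ solves a concave uniformly elliptic equation in $\R^n$. By \eqref{growth2} and \eqref{euclid}, it is a polynomial of degree at most two.
\end{proof}

\section{Interior estimates}

In this section $k\in\{1,2\}$ and $\beta=k+\alpha$, with $0<\alpha<\alpha_k$. When $k=2$, all equations are assumed to be concave in $M$. The convex case follows by changing $u$ to $-u$.

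\subsection{The model equation}

We use a blow-up at large scales, in the manner of Serra \cite{Serra}.

\begin{proposition}\label{modelest}
Every model solution in $B_1$ with $|u|\le1$ satisfies $E_k(u;0,r)\le Cr^\beta$ for $0<r\le1$, where $C=C(G,\lambda,\Lambda,\beta)$.
\end{proposition}

\begin{proof}
Let $e(r)\le1$ be the supremum of $E_k(u;0,r)$ over all such solutions, and let $S(\tau)=\sup_{\tau\le r\le1}r^{-\beta}e(r)$. If $S$ is unbounded, there are $r_j\to0$ and solutions $u_j$ with
\[
a_j:=E_k(u_j;0,r_j)\ge\tfrac12S(r_j)r_j^\beta>0.
\]
For $x\in B_{1/2}$ and $r_j\le r\le1/2$, translation and dilation give
\[
E_k(u_j;x,r)\le e(2r)\le16\,a_j(r/r_j)^\beta.
\]
Let $P_j$ realize $a_j$, and set $v_j=a_j^{-1}(u_j-P_j)\circ\delta_{r_j}$. These are model solutions with
\[
\sup_{B_1}|v_j|=E_k(v_j;0,1)=1,\qquad E_k(v_j;x,r)\le16r^\beta
\]
for $x\in B_{1/(2r_j)}$ and $1\le r\le1/(2r_j)$. As in \eqref{growth2}, they are locally uniformly bounded. By Corollary~\ref{compact}, a subsequence converges to a model solution $v$ on $G$ which satisfies \eqref{growth} and $E_k(v;0,1)=1$. This contradicts Theorem~\ref{liouville}.
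\end{proof}

\subsection{The general equation}

We now follow Caffarelli's perturbation method \cite{Caffarelli}.

\begin{lemma}\label{onestep}
There are $\theta\in(0,1/16)$ and $\eps\in(0,r_0)$ with the following property. Let $\xi\in U'$ and $r\le\eps$. If $u$ solves \eqref{eq} in $U_r(\xi)$, with $|u|\le1$ and $r^3\kappa+r^2\osc_{U_r(\xi)}f\le\eps$, then
\[
E_k(u\circ\Phi_\xi;0,\theta r)\le\theta^\beta.
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{modelest} with an exponent in $(\beta,k+\alpha_k)$. We obtain $\theta$ such that $E_k(v;0,\theta)\le\theta^\beta/2$ for all model solutions in $B_{1/8}$ with $|v|\le1$.

Suppose that the conclusion fails for this $\theta$ along a sequence $\eps_j\to0$. By Lemma~\ref{constant}, a subsequence of $r_j^2f_j\circ\Phi_{\xi_j,r_j}$ converges uniformly to a constant. By Theorem~\ref{holder}, \eqref{distconv} and \eqref{balls}, a further subsequence of $u_j\circ\Phi_{\xi_j,r_j}$ converges uniformly on $B_{1/8}$. By Lemma~\ref{blowup} the limit $v$ is a model solution. It satisfies $|v|\le1$ and $E_k(v;0,\theta)\ge\theta^\beta$, a contradiction.
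\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Remark~\ref{normalize}, we may assume that the sum in parentheses on the right-hand side of the estimate is at most $1$. In both cases $k=1,2$, we then have $r^2\osc_{U_r(\xi)}f\le Cr^\beta$.

\emph{Polynomial approximation.} Fix $\xi\in U'$. Let $\rho_i=\theta^i\rho_0$, where $\rho_0\le\eps$ and $A\ge\rho_0^{-\beta}$ will be chosen independently of $\xi$. We construct $P_i\in\cP_k$, with $P_0=0$, such that
\begin{equation}\label{induction}
\sup_{B_{\rho_i}}|u\circ\Phi_\xi-P_i|\le A\rho_i^\beta.
\end{equation}
Suppose that this holds up to the index $i$. For $j<i$, the coefficients of the monomials of weight $w$ in $P_{j+1}-P_j$ are bounded by $CA\rho_j^{\beta-w}$. Since $w\le k<\beta$, the function $\pi_i=P_i\circ\Phi_\xi^{-1}$ satisfies $\|\pi_i\|_{C^3(U)}\le CA$, with $C$ independent of $i,A,\rho_0$. By Remark~\ref{normalize}, $(u-\pi_i)/(A\rho_i^\beta)$ solves an equation with
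\[
\rho_i^3\tilde\kappa+\rho_i^2\osc_{U_{\rho_i}(\xi)}\tilde f\le C\,\frac{A\rho_i^3+\rho_i^\beta}{A\rho_i^\beta}\le C\big(\rho_0^{3-\beta}+A^{-1}\big).
\]
We choose $\rho_0$ small and then $A$ large, so that this is at most $\eps$. Lemma~\ref{onestep} then provides $P_{i+1}$.

The bounds on the coefficients show that $P_i$ converges to a polynomial $P$ with $\sup_{B_{\rho_i}}|P-P_i|\le C\rho_i^\beta$. The functions $\pi_\xi=P\circ\Phi_\xi^{-1}$ are therefore bounded in $C^3(U)$, and
\begin{equation}\label{pointwise}
|u(x)-\pi_\xi(x)|\le C\,d(\xi,x)^\beta\qquad\text{if }d(\xi,x)<\rho_0/2.
\end{equation}

\emph{Derivatives.} Let $\xi,\xi'\in U'$, with $r=d(\xi,\xi')$ small, and put $g=\pi_\xi-\pi_{\xi'}$. By \eqref{pointwise}, $|g|\le Cr^\beta$ on $B(\xi',3r)$. For $i,j\ge1$, the function $(a,b)\mapsto g(e^{bX_j}e^{aX_i}\xi')$ is bounded in $C^3$, and it is $O(r^\beta)$ for $|a|,|b|\le r$. Its Taylor polynomial of degree two is thus $O(r^\beta)$ on this square. The same reasoning applies to $a\mapsto g(e^{aX_0}\xi')$ for $|a|\le r^2$. We obtain
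\begin{equation}\label{jets}
|X_jg(\xi')|\le Cr^{\beta-1},\qquad|X_iX_jg(\xi')|+|X_0g(\xi')|\le Cr^{\beta-2}.
\end{equation}

Since $\beta>1$, \eqref{pointwise} shows that $X_ju(\xi)$ exists and equals $X_j\pi_\xi(\xi)$. By \eqref{jets},
\begin{equation}\label{firstder}
|X_ju(\xi')-X_j\pi_\xi(\xi')|\le C\,d(\xi,\xi')^{\beta-1}.
\end{equation}
This gives the estimate in (i). If $\beta>2$, then \eqref{firstder} and \eqref{pointwise} show that
\[
X_iX_ju(\xi)=X_iX_j\pi_\xi(\xi),\qquad X_0u(\xi)=X_0\pi_\xi(\xi).
\]
The second bound in \eqref{jets} now gives the estimate in (ii).

Finally, when $\beta>2$, we apply Lemma~\ref{constant} to $u-\pi_\xi$ in $U_r(\xi)$ and let $r\to0$. This gives $\cF[\pi_\xi](\xi)=f(\xi)$, so \eqref{eq} holds at $\xi$. We return to the original vector fields as explained in Section~\ref{sec:lifting}, and we cover $\overline{\Omega'}$ by finitely many neighborhoods.
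\end{proof}

\section{Applications}

\subsection{Smoothness of solutions}

\begin{corollary}
Assume \eqref{F1} and \eqref{F2}. If $F$ and $f$ are smooth, and $F$ is concave or convex in $M$, then every continuous viscosity solution of \eqref{eq} belongs to $C^\infty(\Omega)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, $u$ is a classical solution which is locally in $C_X^{2,\alpha}$. Street's theorem \cite[Chapter 9]{Street} states that such a solution of a smooth equation is smooth near a point, provided that the linearization, with coefficients frozen at that point, is maximally subelliptic. Here this operator is $\sum a_{ij}X_iX_j+\sum b_iX_i+X_0$, with constant coefficients and $(a_{ij})$ symmetric and positive definite. It is maximally subelliptic by \cite{RS}.
\end{proof}

\subsection{Hypoelliptic Bellman equations}

\begin{corollary}
Let $A_\nu,b_\nu,g_\nu$ be bounded and Lipschitz on $\Omega$, uniformly in a parameter $\nu$, with $\lambda I\le A_\nu\le\Lambda I$. Let $c\in C^\alpha_X(\Omega)$, where $0<\alpha<\alpha_2$. Then every continuous viscosity solution of
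\[
\inf_\nu\big\{\tr(A_\nu\hH u)+\langle b_\nu,\gH u\rangle+g_\nu\big\}+X_0u=cu
\]
is a classical solution and is locally in $C_X^{2,\alpha}$.
\end{corollary}

\begin{proof}
Subtracting $\inf_\nu g_\nu$ from both sides gives a concave equation \eqref{eq} with $f=cu-\inf_\nu g_\nu$. By Theorem~\ref{main}(i), $f$ is locally in $C^\alpha_X$. We then apply Theorem~\ref{main}(ii).
\end{proof}

For instance, in Example~\ref{kinetic}, every continuous viscosity solution of $\partial_tu+v\cdot\nabla_xu=\cM^\pm(D_v^2u)$ has locally H\"older continuous derivatives $D_v^2u$ and $(\partial_t+v\cdot\nabla_x)u$, for every value of $\Lambda/\lambda$.

\subsection{Entire solutions on Carnot groups}

\begin{corollary}
Let $u$ be a continuous viscosity solution of $F(\hH u)=0$ on a Carnot group of rank $n$, where $F$ satisfies \eqref{F1} and $F(0)=0$. Suppose that $|u(x)|\le C(1+d(0,x))^\beta$.
\begin{enumerate}
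\item If $\beta<1+\alpha_1$, then $u$ is an affine function of the horizontal coordinates.
\item If $F$ is concave or convex and $\beta<2+\alpha_2$, then $u$ is a polynomial of homogeneous degree at most two.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $k=1$ in (i) and $k=2$ in (ii). We may assume that $\beta\ge0$, and we choose $\alpha\in(0,\alpha_k)$ with $\beta<k+\alpha$. Theorem~\ref{main}, applied to $u\circ\delta_R$, bounds the $\alpha$-H\"older seminorm on $B(0,R/2)$ of the horizontal derivatives of order $k$ by $CR^{\beta-k-\alpha}$. These derivatives are therefore constant. Hence the left invariant fields in the layers above the $k$-th annihilate $u$, and those in the $k$-th layer map it to constants. The conclusion follows by integration in exponential coordinates.
\end{proof}

\section{Beyond a fixed frame}

The results also apply to equations written intrinsically on a manifold. Let $\Ho$ be a bracket generating subbundle of rank $n$ of the tangent bundle of a Riemannian manifold. Let $\nabla$ be a metric connection preserving $\Ho$, for example the one used in \cite{BY}. In a local orthonormal frame of $\Ho$, the symmetrized horizontal Hessian has the form
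\[
\mathrm{Hess}_\Ho^{\nabla,\mathrm{sym}}u=\hH u-\sum_{l=1}^n(X_lu)\,\Gamma_l(x),
\]
where the $\Gamma_l$ are smooth symmetric matrices. Let $F_0$ be invariant under orthogonal conjugation, satisfy \eqref{F1}, and vanish at $0$. Then $F(x,p,M)=F_0(M-\sum_lp_l\Gamma_l(x))$ locally satisfies \eqref{F1} and \eqref{F2}, and it is concave or convex in $M$ when $F_0$ is. Theorem~\ref{main} therefore applies to $F_0(\mathrm{Hess}_\Ho^{\nabla,\mathrm{sym}}u)=f$, with no equiregularity assumption on $\Ho$.

The Lipschitz dependence of $F$ on $x$ is used in Proposition~\ref{Bochner}. We have not treated second order coefficients which are only H\"older continuous.

\end{document}
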